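\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddbar}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}

\title{Rational curves and systolic inequalities\\ on complete K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

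\begin{document}
\maketitle

\begin{abstract}
We prove that a complete K\"ahler manifold $(X^n,\omega)$ of bounded geometry with uniformly positive scalar curvature is covered by rational curves. Through every point passes a rational curve $C$ with $\inf_XS(\omega)\cdot\Area(C)\le2\pi n(n+1)$, and only projective space with a Fubini--Study metric attains this constant. The key step is a sharp inequality between the Nevanlinna characteristics of the Ricci form and of $\omega$, valid for all holomorphic discs centred at a point that lies on no short rational curve. We obtain it from the second variation of an extremal disc, without reduction to positive characteristic. For compact $X$, the argument also gives analytic proofs of the existence theorems for rational curves due to Mori, Miyaoka--Mori, Boucksom--Demailly--P\u aun--Peternell and Ou.
\end{abstract}

\tableofcontents

\section{Introduction}

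The homological $2$-systole $\sys_2(g)$ of a Riemannian manifold is the infimum of the areas of its homologically nontrivial integral $2$-cycles. Positive scalar curvature bounds it in some situations. In dimension three, an area-minimizing sphere has area at most $8\pi/\min\operatorname{scal}$ \cite{BBN10}. On $S^2\times S^2$ and $\PP^n$, Dirac operators bound its stable version \cite{Str26,CHZ26}.

The strongest results concern K\"ahler metrics. Write $S(\omega)=\operatorname{tr}_\omega\Ric(\omega)$, which is half the Riemannian scalar curvature. On a compact K\"ahler manifold $X^n$ with $S(\omega)>0$,
\begin{equation}\label{eq:compact}
 \min_XS(\omega)\cdot\sys_2(\omega)\le2\pi n(n+1).
\end{equation}
This is due to Sha \cite{Sha26} for surfaces and to Tsiamis \cite{Tsi26} in general. Sha and Wang \cite{SW26} showed that $n$ can be replaced by the rational dimension of $X$.

The small cycles in \eqref{eq:compact} are rational curves, and they are supplied by algebraic geometry. Positivity of the total scalar curvature prevents $K_X$ from being pseudo-effective (see \cite{HW12}). Then $X$ is uniruled, by \cite{BDPP13} if it is projective and by Ou \cite{Ou25} in general. These theorems rest on the bend-and-break method of Mori and Miyaoka--Mori \cite{Mor79,MM86}, which applies the Frobenius morphism in positive characteristic. This route does not explain analytically why curvature produces holomorphic spheres. It is also unavailable on open manifolds, where there is no algebraic model and no compact curve to start from.

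\vspace{2mm}

In this paper we construct the rational curves directly, and compactness is no longer needed. All manifolds are connected. We say that $(X,\omega)$ has \emph{bounded geometry} if it is complete, its injectivity radius is positive, and its curvature tensor and each of its covariant derivatives are bounded. For $x\in X$ put
\[
 a(x):=\inf\Bigl\{\int_{\PP^1}g^*\omega:\ g:\PP^1\to X\text{ holomorphic and nonconstant},\ x\in g(\PP^1)\Bigr\},
\]
with $a(x)=\infty$ if there is no such map. A rational curve is nonzero in real homology. Hence $a(x)$ bounds from above both $\sys_2(\omega)$ and the least area of a noncontractible sphere.

\begin{theorem}\label{thm:sys}
Let $(X^n,\omega)$ be a K\"ahler manifold of bounded geometry with $\inf_XS(\omega)>0$. Then every point $x\in X$ lies on a rational curve, and
\begin{equation}\label{eq:main}
 \inf_XS(\omega)\cdot a(x)\le2\pi n(n+1).
\end{equation}
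Equality holds at some point if and only if $(X,\omega)$ is $\PP^n$ with a multiple of the Fubini--Study metric.
\end{theorem}

In particular \eqref{eq:compact} extends to open manifolds of bounded geometry. A Stein manifold, or a manifold with $\pi_2=0$, carries no K\"ahler metric of bounded geometry and uniformly positive scalar curvature. The assumption on the injectivity radius cannot be dropped (Example~\ref{ex:cusp}). The bounds on derivatives of the curvature are used only in the equality case. We do not obtain the refinement of \cite{SW26} by the rational dimension for open manifolds.

Theorem~\ref{thm:sys} follows from a statement with no sign condition on the curvature. If $\theta$ is a closed real $(1,1)$-form, a function $u\not\equiv-\infty$ is \emph{$\theta$-psh} if $u+\varphi$ is plurisubharmonic whenever $\theta=\ddbar\varphi$ locally.

\begin{theorem}\label{thm:psh}
Let $(X^n,\omega)$ be a K\"ahler manifold of bounded geometry and let $1\le p\le n$. Let $L$ be a Hermitian holomorphic line bundle with bounded curvature form $\vartheta$, and let $\iota:L\to\Lambda^pT^{1,0}X$ be a bounded holomorphic bundle map. If $\iota(x)\ne0$ and
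\[
 t>\frac{2\pi(p+1)}{a(x)},
\]
then there is a $(t\omega-\vartheta)$-psh function $u\le0$ on $X$ with $u(x)>-\infty$.
\end{theorem}

The main case is $L=K_X^{-1}$, $p=n$ and $\vartheta=\Ric(\omega)$. On compact manifolds it has the following consequences.

\begin{corollary}\label{cor:compact}
Let $(X^n,\omega)$ be a compact K\"ahler manifold, and put $\gamma_t=2\pi c_1(K_X)+t[\omega]$ for $t>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\gamma_t$ is not pseudo-effective, every point of $X$ lies on a rational curve of area at most $2\pi(n+1)/t$. In particular, $X$ is uniruled if $K_X$ is not pseudo-effective.
\item If $\gamma_t$ is pseudo-effective, every pole of a potential with minimal singularities in $\gamma_t$ lies on a rational curve of area at most $2\pi(n+1)/t$.
\item If $\gamma_t$ is nef but not K\"ahler, there is a rational curve $C$ with $\gamma_t\cdot C=0$ and $0<-K_X\cdot C\le n+1$.
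\end{enumerate}
\end{corollary}

Much of this corollary is known by algebraic methods. Uniruledness in (i) is the theorem of \cite{Mor79,MM86,BDPP13,Ou25}, and the constant $n+1$ in the projective case is due to Jovanovic--Lehmann--Riedl \cite{JLR25}. Part (ii) is a quantitative K\"ahler relative of Takayama's theorem on base loci \cite{Tak08}. Part (iii) is the existence statement in the cone theorem \cite{Mor82,CH20,Ou25}. On compact manifolds, the case $p<n$ of Theorem~\ref{thm:psh} is related to the theorems of Brunella \cite{Bru06} and Campana--P\u aun \cite{CP19}.

Analytic constructions of rational curves go back to Siu and Yau \cite{SY80}, who assumed positive bisectional curvature, and Siu \cite{Siu09} proposed an approach for Fano manifolds. We claim no priority for a characteristic-zero proof in the compact Fano case, where deformations of discs may well have been used before.

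\vspace{2mm}

We now describe the proof. Closed curves are replaced by holomorphic discs $f$ centred at $x$, and degrees by Nevanlinna characteristics $T_\theta(f)$. By the theory of Poletsky \cite{Pol91}, Theorem~\ref{thm:psh} for $L=K_X^{-1}$ amounts to the inequality
\begin{equation}\label{eq:intro-disc}
 T_{\Ric}(f)\le t\,T_\omega(f)+C .
\end{equation}
The left side has a deformation-theoretic meaning. Take a holomorphic frame of $f^*T^{1,0}X$ that is unitary on the boundary circle. Its squared volume at the centre is $e^{T_{\Ric}(f)}$. So when $T_{\Ric}(f)$ is large, the disc has deformations that are large near the centre and small on the boundary. This replaces the Riemann--Roch count. There is no genus term, and hence no need for Frobenius.

These deformations hardly affect the characteristics to second order, because the complex Hessian of $T_\theta$ is a boundary integral when $\theta$ is closed. On the other hand, if no short rational curve passes through $x$, a Schwarz lemma bounds the size of $f$ near the centre in terms of $T_\omega(f)$. We play these facts against each other by maximizing a modification of $T_{\Ric}-tT_\omega$.

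The difficulty is to make the maximum exist without spoiling the second variation. We use two devices, each with a complex Hessian of the favourable sign. Evaluating the positive part of the functional on a smaller disc makes it upper semicontinuous. Subtracting a small multiple of the Green energy of $f^*\omega$ prevents bubbling. Variations of the domain then show that the maximizer is continuous up to the boundary, in analogy with Lempert's H\"older estimate for extremal discs \cite{Lem81}.

\paragraph{Organization of the paper.}
Section~\ref{sec:discs} collects the properties of discs that we need, including the Schwarz lemma and the convexity of the Green energy. Section~\ref{sec:extremal} constructs the extremal disc and proves its boundary regularity. Section~\ref{sec:second} computes the second variation and proves Theorem~\ref{thm:psh}. Section~\ref{sec:systolic} proves Theorem~\ref{thm:sys} and Corollary~\ref{cor:compact}.

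\section{Holomorphic discs}\label{sec:discs}

Throughout, $(X^n,\omega)$ has bounded geometry. For $\theta=\sqrt{-1}\,\theta_{i\bar j}\,dz^i\wedge d\bar z^j$ and $v\in T^{1,0}X$, we write $\theta(v)=\theta_{i\bar j}v^i\bar v^j$ and $|v|^2=\omega(v)$. The Ricci form is $\Ric(\omega)=-\ddbar\log\det(\omega_{i\bar j})$. We put $\D_r=\{|z|<r\}$ and $\D=\D_1$, and $\oint_rh$ denotes the mean value of $h$ on the circle $|z|=r$.

\subsection{Characteristic functions and the disc formula}

For a holomorphic map $f:\D\to X$ and a real $(1,1)$-form $\theta$, define
\[
 T_\theta(f;r)=\frac1\pi\int_{\D_r}\log\frac r{|z|}\;f^*\theta,
 \qquad
 \Area(f;r)=\int_{\D_r}f^*\omega .
\]
We omit $r$ when $r=1$, and we omit $\theta$ when $\theta=\omega$. If $T(f)<\infty$, then $T_\theta(f)$ converges absolutely for every bounded $\theta$. We have
\begin{equation}\label{eq:T-area}
 T(f;r)=\frac1\pi\int_0^r\Area(f;\tau)\,\frac{d\tau}\tau .
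\end{equation}
If $f^*\theta=\ddbar\varphi$, Jensen's formula gives
\begin{equation}\label{eq:jensen}
 T_\theta(f;r)=\oint_r\varphi-\varphi(0).
\end{equation}

We use the following form of the theorem of Poletsky and Rosay \cite{Pol91,Ros03}. It is the smooth case, with zero obstacle, of Magn\'usson's disc formula \cite{Mag12}.

\begin{theorem}\label{thm:poletsky}
Let $\theta$ be a difference of two smooth closed semipositive $(1,1)$-forms on a connected complex manifold $X$. Then
\[
 u(y):=\inf\{T_\theta(h):\ h\text{ holomorphic from a neighbourhood of }\overline\D\text{ to }X,\ h(0)=y\}
\]
is either identically $-\infty$ or $\theta$-psh.
\end{theorem}

Constant discs show that $u\le0$.

\subsection{A Schwarz lemma}

We recall two standard consequences of bounded geometry, the mean value inequality and monotonicity (see \cite{Sik94} and \cite[Chapter~4]{MS12}).
\begin{enumerate}[label=\textup{(R\arabic*)}]
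\item There are $\eps_0,C_0>0$ with the following property. If $f$ is holomorphic on a disc with centre $z_0$ and radius $\tau$, and has area $\mathsf a\le\eps_0$ there, then $|f'(z_0)|^2\le C_0\mathsf a/\tau^2$.
\item A compact connected holomorphic curve of area at most $A$ lies within a distance $C(A)$ of its boundary. If its boundary is empty, it has diameter at most $C(A)$.
\end{enumerate}
By (R2) and Gromov's compactness theorem, the infimum $a(x)$ is attained when it is finite.

Fix $x\in X$ and a holomorphic chart $\chi$ with $\chi(x)=0$. We choose it defined near the closure of a relatively compact open set $U$, which it maps onto the unit ball of $\C^n$.

\begin{lemma}\label{lem:schwarz}
Let $0<A<a(x)$. There is $\Lambda\ge1$ such that every holomorphic $f:\D\to X$ with $f(0)=x$ and $T(f)<\infty$ maps the disc of radius $\Lambda^{-1}e^{-\pi T(f)/A}$ into $U$.
\end{lemma}

\begin{proof}
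Let $\rho_0(f)\in(0,1]$ be the largest radius with $f(\D_{\rho_0(f)})\subset U$. We claim that for some $\Lambda\ge1$,
\begin{equation}\label{eq:claim}
 \Lambda\rho_0(f)<1\quad\Longrightarrow\quad\Area(f;\Lambda\rho_0(f))>A .
\end{equation}
Suppose that $f_j$ violates this for $\Lambda=j$, and put $g_j(z)=f_j(\rho_0(f_j)z)$. Then $g_j$ has area at most $A$ on $\D_j$. Also $g_j(0)=x$, and $g_j(\overline\D)$ meets $\partial U$. By the length--area inequality, some circle with radius in $[j/2,j]$ has image of length at most $C\sqrt A$. By (R2), the sets $g_j(\D_{j/2})$ therefore lie in a fixed compact set.

By Gromov compactness \cite[Chapters~4 and~5]{MS12}, a subsequence converges to a holomorphic map $\C\to X$ with finitely many trees of spheres attached. The total area is at most $A$. The map on $\C$ extends to $\PP^1$ by removal of singularities. The union of the images of all components is connected, and it contains $x$ and a point of $\partial U$. Hence a nonconstant component passes through $x$. This contradicts $A<a(x)$ and proves \eqref{eq:claim}.

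If $\Lambda\rho_0(f)\ge1$, the conclusion is clear. Otherwise \eqref{eq:T-area} and \eqref{eq:claim} give $\pi T(f)\ge A\log\bigl(1/(\Lambda\rho_0(f))\bigr)$, as required.
\end{proof}

\subsection{The Green energy}

Let $G(z,w)=\log|(1-\bar zw)/(z-w)|$ be the Green function of $\D$. For holomorphic $f:\D\to X$ define
\[
 E(f)=\iint_{\D\times\D}G(z,w)\,d\mu_f(z)\,d\mu_f(w)\in[0,\infty],
 \qquad \mu_f=\frac1\pi f^*\omega .
\]
The Green function is conformally invariant and increases with the domain. Hence
\begin{equation}\label{eq:monotone}
 E(f\circ\phi)\le E(f),\qquad T(f\circ\phi)\le T(f)
\end{equation}
for every injective holomorphic $\phi:\D\to\D$ with $\phi(0)=0$. Moreover $E(f(\lambda\,\cdot))\uparrow E(f)$ as $\lambda\uparrow1$.

\begin{lemma}\label{lem:normal}
A sequence of holomorphic maps $f_j:\D\to X$ with $f_j(0)=x$ and $\sup_jE(f_j)<\infty$ has a subsequence converging smoothly on compact subsets of $\D$.
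\end{lemma}

\begin{proof}
Let $B$ be the disc with centre $z_0$ and radius $\tau<(1-|z_0|)/4$. On $B\times B$ we have $G\ge\log\bigl((1-|z_0|)/4\tau\bigr)$. Therefore
\[
 \mu_{f_j}(B)^2\,\log\frac{1-|z_0|}{4\tau}\le E(f_j).
\]
So $f_j$ has area at most $\eps_0$ on $B$ if $\tau$ is small, uniformly in $j$ and locally uniformly in $z_0$. By (R1) the derivatives $f_j'$ are locally uniformly bounded. Since $X$ is complete, the Arzel\`a--Ascoli theorem applies.
\end{proof}

The next lemma says that $-E$ is plurisubharmonic up to a boundary term.

\begin{lemma}\label{lem:energy}
Let $(z,s)\mapsto f_s(z)\in X$ be holomorphic on a bidisc $\D_R\times\D_\eta$ with $R>1$. Then
\[
 \partial_s\partial_{\bar s}E(f_s)\le\frac2\pi\,\Area(f_s)\,\max_{|z|=1}|\partial_sf_s(z)|^2 .
\]
\end{lemma}

\begin{proof}
Write the pullback of $\omega$ as $\ddbar\varphi$, with $\varphi$ smooth and plurisubharmonic on the bidisc. Subscripts on $\varphi$ and $w$ denote derivatives. Integrals are over $\D$ with respect to Lebesgue measure.

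Let $H$ denote harmonic extension in $z$ from the unit circle, and put $w=H\varphi-\varphi$. The measure $\mu_{f_s}$ has density $\frac2\pi\varphi_{z\bar z}$, and $w$ is its Green potential. Hence $2\pi E(f_s)=\int|\nabla w|^2$. All $s$-derivatives of $w$ vanish on the unit circle. Integration by parts therefore gives
\begin{equation}\label{eq:E-hess}
 2\pi\,\partial_s\partial_{\bar s}E(f_s)
 =2\int|\nabla w_s|^2+2\int\nabla w\cdot\nabla w_{s\bar s}
 =8\int|w_{s\bar z}|^2+8\int\bigl(H\varphi_{s\bar s}-\varphi_{s\bar s}\bigr)\varphi_{z\bar z}.
\end{equation}
We have $w_{s\bar z}=\partial_{\bar z}H\varphi_s-\varphi_{s\bar z}$. The first term on the right is antiholomorphic in $z$. It is $L^2$-orthogonal to $w_{s\bar z}$, because $w_s$ vanishes on the circle. Using also the plurisubharmonicity of $\varphi$, we get
\[
 \int|w_{s\bar z}|^2\le\int|\varphi_{s\bar z}|^2\le\int\varphi_{s\bar s}\,\varphi_{z\bar z}.
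\]
So \eqref{eq:E-hess} yields $\partial_s\partial_{\bar s}E(f_s)\le2\int(H\varphi_{s\bar s})\,d\mu_{f_s}$. Since $\varphi_{s\bar s}=|\partial_sf_s|^2$, the maximum principle finishes the proof.
\end{proof}

\section{The extremal disc}\label{sec:extremal}

In this section and the next we fix $L,\vartheta,\iota,p,x$ as in Theorem~\ref{thm:psh}. We also fix $A$ with $0<A<a(x)$ and put
\[
 t=\frac{2\pi(p+1)}A .
\]
Our goal is the following form of \eqref{eq:intro-disc}.

\begin{theorem}\label{thm:disc}
There is a constant $C$ such that $T_\vartheta(h)\le t\,T(h)+C$ for every holomorphic map $h$ from a neighbourhood of $\overline\D$ to $X$ with $h(0)=x$.
\end{theorem}

\subsection{The functional}

Choose $b\ge1$ with $-(b-1)\omega\le\vartheta\le(b-1)\omega$, and put $\alpha=(b+t)\omega-\vartheta$. Then $\alpha$ is closed, and
\begin{equation}\label{eq:alpha}
 \omega\le\alpha\le(2b+t)\omega,
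 \qquad
 T_\vartheta-tT=bT-T_\alpha .
\end{equation}
Let $\cD$ be the set of holomorphic maps $f:\D\to X$ with $f(0)=x$ and $T(f)<\infty$. With $\Lambda$ as in Lemma~\ref{lem:schwarz}, define
\[
 \rho(T)=\frac1{2\Lambda}\,e^{-\pi T/A}\le\frac12 .
\]
Every $f\in\cD$ maps $\D_{2\rho(T(f))}$ into $U$. For $\tau<2\rho(T(f))$ we may therefore set
\[
 j(f,\tau)=\oint_\tau|\chi\circ f|^2,
 \qquad
 J(f)=j\bigl(f,\rho(T(f))\bigr).
\]
If $\chi\circ f=\sum_{k\ge1}c_kz^k$, then $j(f,\tau)=\sum|c_k|^2\tau^{2k}$ and $\sum|c_k|^2(2\rho(T(f)))^{2k}\le1$. Hence
\begin{equation}\label{eq:j}
 0\le j(f,\tau)\le1,\qquad 0\le\tau\,\partial_\tau j(f,\tau)\le1
 \qquad\text{for }\tau\le\rho(T(f)).
\end{equation}

For parameters $r\in(\frac12,1)$ and $\eps,\delta\in(0,1)$, define $\cF:\cD\to[-\infty,\infty)$ by
\begin{equation}\label{eq:F}
 \cF(f)=b\,T(f;r)-T_\alpha(f)-\eps\,T(f)^2+J(f)-\delta E(f).
\end{equation}
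Since $T(f;r)\le T(f)$, \eqref{eq:alpha} and \eqref{eq:j} give
\begin{equation}\label{eq:F-upper}
 \cF(f)\le T_\vartheta(f)-t\,T(f)+1 .
\end{equation}

\begin{proposition}\label{prop:exist}
The functional $\cF$ attains its maximum on $\cD$. Every maximizer $f$ satisfies $E(f)<\infty$ and $\eps\,T(f)\le b+1$.
\end{proposition}

\begin{proof}
The constant disc has $\cF=0$. If $\cF(f)\ge0$, then
\[
 \eps\,T(f)^2+\delta E(f)\le b\,T(f)+1 .
\]
This gives $\eps T(f)\le b+1$, and a bound for $E(f)$ depending on $\eps$ and $\delta$.

Take a maximizing sequence $f_k$ with $\cF(f_k)\ge0$. By Lemma~\ref{lem:normal} we may assume that $f_k\to f$ smoothly on compact sets, and that $T(f_k)$ has a limit $T'$. Then $T(f_k;r)\to T(f;r)$. By Fatou's lemma, $T$, $T_\alpha$ and $E$ are lower semicontinuous along the sequence. In particular $f\in\cD$ and $T(f)\le T'$. Since $\rho$ is decreasing and $j(f,\cdot)$ is increasing,
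\[
 \lim J(f_k)=j(f,\rho(T'))\le J(f).
\]
Thus $\cF(f)\ge\limsup\cF(f_k)$.
\end{proof}

\subsection{Regularity up to the boundary}

\begin{proposition}\label{prop:regular}
Every maximizer $f$ extends continuously to $\overline\D$ and satisfies
\begin{equation}\label{eq:area}
 \Area(f)\le A_*(r,\eps):=\pi+\frac{\pi b(b+1)}{\eps\log(1/r)} .
\end{equation}
\end{proposition}

Note that $A_*$ does not depend on $\delta$.

\begin{proof}
Put $\rho=\rho(T(f))$, and let $\phi:\D\to\D$ be injective and holomorphic with $\phi(0)=0$. By \eqref{eq:monotone}, replacing $f$ by $f\circ\phi$ does not increase $T$ or $E$. In particular $J(f\circ\phi)\ge j(f\circ\phi,\rho)$. The inequality $\cF(f\circ\phi)\le\cF(f)$ therefore implies
\begin{equation}\label{eq:domain}
 T_\alpha(f)-T_\alpha(f\circ\phi)
 \le b\bigl[T(f;r)-T(f\circ\phi;r)\bigr]+\bigl[j(f,\rho)-j(f\circ\phi,\rho)\bigr].
\end{equation}

First take $\phi(z)=\lambda z$ with $\lambda<1$. By \eqref{eq:T-area} and $\alpha\ge\omega$, the left side of \eqref{eq:domain} is at least $\pi^{-1}\Area(f;\lambda)\log(1/\lambda)$. By \eqref{eq:T-area} and \eqref{eq:j}, the right side is at most $\bigl(\pi^{-1}b\Area(f;r)+1\bigr)\log(1/\lambda)$. Letting $\lambda\to1$ gives
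\[
 \Area(f)\le b\Area(f;r)+\pi .
\]
Also $\Area(f;r)\log(1/r)\le\pi T(f)\le\pi(b+1)/\eps$. This proves \eqref{eq:area}.

Next fix $\zeta$ with $|\zeta|=1$, and let $\phi_\tau$, $\tau\ge0$, be the Loewner flow
\[
 \partial_\tau\phi_\tau=-\phi_\tau\,\frac{\zeta+\phi_\tau}{\zeta-\phi_\tau},
 \qquad\phi_0(z)=z .
\]
Each $\phi_\tau$ is an injective holomorphic self-map of $\D$ fixing $0$. On $\overline\D_r$ we have $|\phi_\tau(z)|\le|z|$ and $|\phi_\tau(z)-z|\le2\tau/(1-r)$. Apply \eqref{eq:jensen} to a potential of $f^*\omega$ on $\D$, and recall that $\rho<r$. It follows that the right side of \eqref{eq:domain} for $\phi=\phi_\tau$ is at most $C_f\tau$, where $C_f$ does not depend on $\zeta$.

The left side equals
\[
 \frac1\pi\int_\D\Bigl(\log\frac1{|z|}-G_\tau(z)\Bigr)f^*\alpha ,
\]
where $G_\tau=-\log|\phi_\tau^{-1}|$ on $\phi_\tau(\D)$ and $G_\tau=0$ elsewhere. The integrand is nonnegative. For fixed $z\ne0$,
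\[
 \lim_{\tau\to0}\frac1\tau\Bigl(\log\frac1{|z|}-G_\tau(z)\Bigr)
 =\operatorname{Re}\frac{\zeta+z}{\zeta-z}=\frac{1-|z|^2}{|\zeta-z|^2}.
\]
Fatou's lemma gives
\begin{equation}\label{eq:poisson}
 \int_\D\frac{1-|z|^2}{|\zeta-z|^2}\,f^*\omega\le\pi C_f
 \qquad\text{for all }|\zeta|=1 .
\end{equation}

Let $d=1-|z_0|$ be small and take $\zeta=z_0/|z_0|$. On the disc with centre $z_0$ and radius $d/2$, the kernel in \eqref{eq:poisson} is at least $2/(9d)$. So $f$ has area $O(d)$ on that disc, and (R1) gives $|f'(z_0)|\le C_f'\,d^{-1/2}$. This bound is integrable along radii. Since $X$ is complete, the maps $f(\lambda\,\cdot)$ converge uniformly on $\overline\D$ as $\lambda\to1$.
\end{proof}

\section{The second variation}\label{sec:second}

From now on we assume that $\delta A_*(r,\eps)\le1$. We fix a maximizer $f$ and put $\rho=\rho(T(f))$. \emph{Constants denoted by $C_1,C_2,\dots$ do not depend on $r$, $\eps$, $\delta$ or $f$.}

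\subsection{Deformations of the extremal disc}

\begin{lemma}\label{lem:chart}
There are $R>1$, a ball $B\subset\C^n$ and a holomorphic map $\Phi:\D_R\times B\to X$ such that each $\Phi(z,\cdot)$ is an open embedding and
\[
 f(z)=\Phi(z,q(z))\qquad(z\in\overline\D),
\]
where $q:\overline\D\to B$ is continuous, and holomorphic on $\D$.
\end{lemma}

\begin{proof}
The map $f$ is continuous on $\overline\D$ and holomorphic on $\D$. By Forstneri\v c \cite[Theorem~1.2]{For07}, its graph has a neighbourhood in $\C\times X$ that admits a fibre-preserving biholomorphism onto an open subset $\Omega$ of a holomorphic vector bundle over a neighbourhood of $\overline\D$. Trivialize this bundle over a slightly larger disc.

The graph of $f$ becomes the graph of a map $q_0:\overline\D\to\C^n$. For some $\eta>0$, the set $\Omega$ contains $\{|z|\le1,\ |w-q_0(z)|\le3\eta\}$. Choose a polynomial $q_1$ with $|q_1-q_0|<\eta$ on $\overline\D$. For $R$ close to $1$, the set $\Omega$ contains $\{|z|<R,\ |w-q_1(z)|<2\eta\}$. Use $w-q_1(z)$ as the fibre coordinate.
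\end{proof}

A section of $f^*T^{1,0}X$ over $\overline\D$ will be called \emph{admissible} if it has the form
\[
 v(z)=\partial_w\Phi(z,q(z))\,y(z),
\]
with $y$ a $\C^n$-valued holomorphic function near $\overline\D$. We write $\|v\|=\max_{|z|=1}|v(z)|$. If $v(0)=0$, then for small $s\in\C$ the maps
\[
 f_s(z)=\Phi\bigl(z,q(z)+s\,y(z)\bigr)
\]
are discs centred at $x$, with $\partial_sf_s|_{s=0}=v$.

Let $\theta$ be a closed real $(1,1)$-form. Since $\D_R\times B$ is convex, $\Phi^*\theta=\ddbar\varphi$ for a smooth function $\varphi$. By \eqref{eq:jensen},
\[
 T_\theta(f_s;\tau)=\oint_\tau\varphi\bigl(z,q+sy\bigr)-\varphi(0,q(0))
 \qquad(0<\tau\le1).
\]
Thus $f_s\in\cD$, the characteristics are smooth in $s$, and
\begin{equation}\label{eq:T-hess}
 \partial_s\partial_{\bar s}\big|_{s=0}T_\theta(f_s;\tau)=\oint_\tau\theta(v).
\end{equation}
The same formula shows that $\ell(v):=\partial_s|_{s=0}T(f_s)$ is complex linear in $v$.

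\begin{proposition}\label{prop:second}
If $v$ is admissible, $v(0)=0$ and $\ell(v)=0$, then
\[
 \oint_\rho|d\chi(v)|^2\le C_1\|v\|^2 .
\]
\end{proposition}

\begin{proof}
Write $\cF(f_s)=\mathcal G(s)-\delta E(f_s)$. The function $\mathcal G$ is smooth near $s=0$. The map $\chi\circ f_s$ is holomorphic in $s$, the first derivatives of $T(f_s)$ vanish at $s=0$, and $\rho'(T)=-\pi\rho/A$. Together with \eqref{eq:T-hess}, this gives
\[
 \partial_s\partial_{\bar s}\mathcal G(0)
 =b\oint_r|v|^2-\oint_1\alpha(v)+\oint_\rho|d\chi(v)|^2
 -\Bigl(2\eps T(f)+\frac\pi A\,\rho\,\partial_\tau j(f,\rho)\Bigr)\oint_1|v|^2 .
\]
The first term is nonnegative and may be discarded. By \eqref{eq:alpha}, \eqref{eq:j} and Proposition~\ref{prop:exist},
\begin{equation}\label{eq:G}
 \partial_s\partial_{\bar s}\mathcal G(0)
 \ge\oint_\rho|d\chi(v)|^2-\Bigl(4b+t+2+\frac\pi A\Bigr)\|v\|^2 .
\end{equation}

We turn to the energy. Since $f$ has finite area and $|q'|\le C_f(1+|f'|)$, we have $q'\in L^2(\D)$. Dominated convergence then gives $\Area(f_s)\to\Area(f)$ as $s\to0$. Moreover $|\partial_sf_s(z)|$ is continuous in $(z,s)$ up to $|z|=1$.

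Apply Lemma~\ref{lem:energy} to $f_s(\lambda\,\cdot)$ with $\lambda<1$, take the mean over $|s|=\eta$, and let $\lambda\uparrow1$. By monotone convergence,
\begin{equation}\label{eq:E-mean}
 \oint_{|s|=\eta}E(f_s)-E(f)\le\eta^2\Bigl(\frac2\pi\Area(f)\|v\|^2+o(1)\Bigr)
 \qquad(\eta\to0).
\end{equation}

Now $\cF(f_s)\le\cF(f)$ for all small $s$. Take the mean over $|s|=\eta$, divide by $\eta^2$ and let $\eta\to0$. By \eqref{eq:E-mean} and \eqref{eq:area},
\[
 \partial_s\partial_{\bar s}\mathcal G(0)\le\frac2\pi\,\delta A_*\|v\|^2\le\|v\|^2 .
\]
Combine this with \eqref{eq:G}.
\end{proof}

\subsection{A frame normalized on the boundary}

In the trivialization given by $\partial_w\Phi$, the metric of $f^*T^{1,0}X$ on the unit circle is a continuous positive definite matrix $g$. Choose a Hermitian matrix trigonometric polynomial $\tilde g$ with $\frac12g\le\tilde g\le2g$. By the matrix Fej\'er--Riesz theorem \cite{Ros68}, $\tilde g=W^*W$ on the circle for a matrix polynomial $W$ that is invertible on $\overline\D$. The columns of $W^{-1}$ define admissible sections $V_1,\dots,V_n$. They form a frame over $\overline\D$, and
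\begin{equation}\label{eq:frame}
 \tfrac12|c|^2\le\Bigl|\sum_ic_iV_i(z)\Bigr|^2\le2|c|^2
 \qquad(|z|=1,\ c\in\C^n).
\end{equation}
After a constant unitary change of frame, the vectors $V_i(0)$ are orthogonal, with lengths
\[
 \sigma_1\ge\sigma_2\ge\dots\ge\sigma_n>0 .
\]

The next estimate is the analogue for discs of the splitting $\mathcal O(2)\oplus\mathcal O(1)^{\oplus(n-1)}$ of the tangent bundle of $\PP^n$ along a line.

\begin{lemma}\label{lem:sigma}
We have $\sigma_1\le C_2\rho^{-2}$, and $\sigma_i\le C_2\rho^{-1}$ for $i\ge2$.
\end{lemma}

\begin{proof}
Choose $c_0>0$ with $|d\chi(\xi)|^2\ge c_0|\xi|^2$ for $\xi\in T_x^{1,0}X$.

Since $\ell$ is linear, there is a unit vector $(c_1,c_2)\in\C^2$ such that $v=z(c_1+c_2z)V_1$ satisfies $\ell(v)=0$. By \eqref{eq:frame}, $\|v\|^2\le4$. The function $\log|d\chi(V_1)|^2$ is subharmonic on $\D_{2\rho}$, and
\[
 \oint_\rho\log|c_1+c_2z|=\log\max\{|c_1|,|c_2|\rho\}\ge\log\frac\rho{\sqrt2}.
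\]
By convexity of the exponential,
\[
 \oint_\rho|d\chi(v)|^2\ge\exp\oint_\rho\log|d\chi(v)|^2\ge\frac{c_0}2\,\rho^4\sigma_1^2 .
\]
Proposition~\ref{prop:second} gives the first bound.

If $n\ge2$, choose instead a unit vector $(c_1,c_2)$ such that $v=z(c_1V_1+c_2V_2)$ satisfies $\ell(v)=0$. Then $\|v\|^2\le2$, and the sub-mean value inequality gives
\[
 \oint_\rho|d\chi(v)|^2\ge c_0\rho^2\,|c_1V_1(0)+c_2V_2(0)|^2\ge c_0\rho^2\sigma_2^2 .
\]
Proposition~\ref{prop:second} gives the second bound.
\end{proof}

\begin{lemma}\label{lem:degree}
We have $T_\vartheta(f)\le2\log(\sigma_1\cdots\sigma_p)+C_3$.
\end{lemma}

\begin{proof}
The bundle $\Phi^*L$ has a holomorphic frame $e$ over $\D_R\times B$. Restrict it to the graph of $q$ and put $\psi=-\log|e|^2$. Then $\psi$ is continuous on $\overline\D$ and $f^*\vartheta=\ddbar\psi$. Choose a polynomial $k$ with $|2\operatorname{Re}k-\psi|\le1$ on the unit circle, and let $\hat e=\exp(k)\,e$. Then $\log|\hat e|^2\le1$ on the circle, and \eqref{eq:jensen} gives
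\[
 \log|\hat e(0)|^2=\oint_12\operatorname{Re}k-\psi(0)\ge T_\vartheta(f)-1 .
\]

Expand $\iota(\hat e)=\sum_Ic_IV_I$, where $V_I=V_{i_1}\wedge\dots\wedge V_{i_p}$ for $i_1<\dots<i_p$. The functions $c_I$ are holomorphic on $\D$ and continuous on $\overline\D$. By \eqref{eq:frame}, they are bounded on the circle by $C(n)\sup_X|\iota|$. By the maximum principle, the same bound holds at $0$. Since $|V_I(0)|\le\sigma_1\cdots\sigma_p$, we obtain
\[
 |\iota(x)|\,|\hat e(0)|\le C(n)\,\sup_X|\iota|\cdot\sigma_1\cdots\sigma_p .
\]
The lemma follows because $\iota(x)\neq0$.
\end{proof}

\subsection{The disc inequality}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
By Lemmas~\ref{lem:sigma} and~\ref{lem:degree} and the definition of $\rho$,
\[
 T_\vartheta(f)\le2(p+1)\log\frac1\rho+C_4=\frac{2\pi(p+1)}A\,T(f)+C_5=t\,T(f)+C_5 .
\]
So \eqref{eq:F-upper} gives $\max_\cD\cF\le C_5+1$.

Now let $h$ be holomorphic near $\overline\D$ with $h(0)=x$. Then $T(h)$ and $E(h)$ are finite, and $J(h)\ge0$. Hence
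\[
 b\,T(h;r)-T_\alpha(h)-\eps\,T(h)^2-\delta E(h)\le C_5+1
\]
whenever $\delta A_*(r,\eps)\le1$. Let $\delta\to0$, then $\eps\to0$, and finally $r\to1$. By \eqref{eq:alpha}, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:psh}]
Put $A=2\pi(p+1)/t$, so that $A<a(x)$. The form $\theta=t\omega-\vartheta=\alpha-b\omega$ is a difference of two K\"ahler forms. Let $u\le0$ be the function of Theorem~\ref{thm:poletsky}. By Theorem~\ref{thm:disc}, $u(x)>-\infty$. Therefore $u$ is $\theta$-psh.
\end{proof}

\section{Systolic inequalities on complete K\"ahler manifolds}\label{sec:systolic}

We now apply Theorem~\ref{thm:psh} with $L=\Lambda^nT^{1,0}X$, $\iota$ the identity, and $\vartheta=\Ric(\omega)$.

\subsection{The sharp inequality}

One positive eigenvalue of the Ricci form is enough to produce rational curves.

\begin{proposition}\label{prop:eigen}
Let $(X^n,\omega)$ have bounded geometry. Suppose that at every point the largest eigenvalue of $\Ric(\omega)$ with respect to $\omega$ is at least $\kappa>0$. Then $a(x)\le2\pi(n+1)/\kappa$ for every $x\in X$.
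\end{proposition}

\begin{proof}
Let $t>2\pi(n+1)/a(x)$, and let $u\le0$ be given by Theorem~\ref{thm:psh}. Since $X$ is complete with bounded curvature, there is a smooth proper function $\psi\ge0$ with $\ddbar\psi\le C\omega$ \cite{Tam10}. If $X$ is compact, take $\psi=0$.

For $\eta>0$, the upper semicontinuous function $u-\eta\psi$ attains a finite maximum at some point $y$. A smooth function touching a plurisubharmonic function from above has semipositive complex Hessian at the point of contact. Hence
\[
 t\omega-\Ric(\omega)+\eta\,\ddbar\psi\ge0\qquad\text{at }y .
\]
It follows that $\kappa\le t+C\eta$. Let $\eta\to0$ and $t\downarrow2\pi(n+1)/a(x)$. We obtain $\kappa\le2\pi(n+1)/a(x)$, and in particular $a(x)<\infty$.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:sys}]
The largest eigenvalue of $\Ric(\omega)$ is at least $S(\omega)/n$. Apply Proposition~\ref{prop:eigen} with $\kappa=\inf_XS(\omega)/n$.
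\end{proof}

The following example shows that the injectivity radius matters.

\begin{example}\label{ex:cusp}
On $\C^2$, consider $\omega=\ddbar P(\log|z|^2)$ with momentum $\tau=P'\in[0,1)$ and profile
\[
 P''=\varphi(\tau)=\tau(1-\tau)^2\bigl(1-\tfrac\tau2\bigr).
\]
Since $\varphi(0)=0$ and $\varphi'(0)=1$, the metric is smooth at the origin. The double zero at $\tau=1$ makes it complete, with a cusp along the line at infinity. In a unitary frame, the curvature components are constant multiples of the polynomials $\varphi''$, $(\varphi/\tau)'$ and $(\tau-\varphi)/\tau^2$. So the curvature is bounded. Finally,
\[
 S(\omega)=\frac{2-(\tau\varphi)''}\tau=15-24\tau+10\tau^2\ge1 .
\]
Taking products with flat factors, $\C^n$ has a complete K\"ahler metric with bounded curvature and $S\ge1$ for every $n\ge2$. It contains no rational curve.
\end{example}

\subsection{Compact manifolds}

\begin{proof}[Proof of Corollary~\ref{cor:compact}]
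The form $t\omega-\Ric(\omega)$ represents $\gamma_t$. If $a(x)>2\pi(n+1)/t$, Theorem~\ref{thm:psh} gives a positive current in $\gamma_t$ whose potential is finite at $x$. This proves (i) and (ii). For the last sentence of (i), note that the pseudo-effective cone is closed.

If a potential with minimal singularities has no poles, all its Lelong numbers vanish, and the class is nef by Demailly's regularization theorem \cite{Dem92}. So (i) and (ii) show that whenever $\gamma_t$ is not nef, $X$ contains a rational curve of area at most $2\pi(n+1)/t$.

For (iii), rescale $\omega$ so that $t=1$, and write $\gamma=\gamma_1$. For $0<\eps<1$, choose a K\"ahler form $\omega_\eps$ in $\gamma+\eps[\omega]$. The class
\[
 2\pi c_1(K_X)+\frac{1-\eps}\eps\,[\omega_\eps]=\frac1\eps\,\gamma-\eps[\omega]
\]
is not nef, because $\gamma$ is not K\"ahler. By the previous paragraph applied to $\omega_\eps$, there is a rational curve $C_\eps$ with
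\[
 \gamma\cdot C_\eps+\eps\,[\omega]\cdot C_\eps\le\frac{2\pi(n+1)\,\eps}{1-\eps}.
\]
Both terms on the left are nonnegative. So the areas $[\omega]\cdot C_\eps$ are bounded as $\eps\to0$, and the homology class of $C_\eps$ is constant along a subsequence. A curve $C$ in this subsequence satisfies $\gamma\cdot C=0$ and $[\omega]\cdot C\le2\pi(n+1)$. Since $-2\pi K_X\cdot C=[\omega]\cdot C$, this proves (iii).
\end{proof}

\subsection{Equality and rigidity}

\begin{proof}[Proof of the equality case in Theorem~\ref{thm:sys}]
For the Fubini--Study metric, the lines give equality. Conversely, suppose that equality holds in \eqref{eq:main} at $x$. Put
\[
 t_0=\frac1n\inf_XS(\omega)=\frac{2\pi(n+1)}{a(x)},
\]
and choose $t_j\downarrow t_0$ with $t_j>t_0$. Theorem~\ref{thm:psh} gives functions $u_j$, bounded above, with
\begin{equation}\label{eq:uj}
 t_j\omega-\Ric(\omega)+\ddbar u_j\ge0 .
\end{equation}
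Normalize them by $\sup_Xu_j=0$, and choose $y_j$ with $u_j(y_j)>-1/j$. The trace of \eqref{eq:uj} gives
\[
 \Delta_\omega u_j\ge S(\omega)-nt_j\ge-n(t_j-t_0).
\]
Apply the weak Harnack inequality to $-u_j\ge0$. Its constants are uniform by bounded geometry, so
\begin{equation}\label{eq:L1}
 \int_{B(y_j,R)}|u_j|\,\omega^n\longrightarrow0\qquad\text{for every }R>0 .
\end{equation}

A subsequence of the pointed K\"ahler manifolds $(X,\omega,y_j)$ converges smoothly to a complete K\"ahler manifold $(X_\infty,\omega_\infty)$. Test \eqref{eq:uj} against compactly supported positive forms and use \eqref{eq:L1}. In the limit we get $\Ric(\omega_\infty)\le t_0\omega_\infty$. Since $S(\omega_\infty)\ge nt_0$, it follows that $\Ric(\omega_\infty)=t_0\omega_\infty$. By Myers' theorem $X_\infty$ is compact. Hence $X$ is compact, and $(X_\infty,\omega_\infty)=(X,\omega)$.

Thus $X$ is a Fano manifold with $2\pi c_1(X)=t_0[\omega]$. Every rational curve $C$ through $x$ satisfies
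\[
 -K_X\cdot C\ge\frac{t_0\,a(x)}{2\pi}=n+1 .
\]
The union of the rational curves of anticanonical degree at most $n$ is Zariski closed and does not contain $x$. So every rational curve through a general point has anticanonical degree at least $n+1$. By the theorem of Cho--Miyaoka--Shepherd-Barron \cite{CMSB02}, $X\cong\PP^n$. By the uniqueness of K\"ahler--Einstein metrics \cite{BM87}, $\omega$ is a multiple of the Fubini--Study metric, up to an automorphism.
\end{proof}

\end{document}
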